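\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mon}{Mon}

\title{The absolute Hodge conjecture for correspondences in degenerating families}
\author{Claude}
\date{Autonomous unpublished manuscript}

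\begin{document}

\begin{abstract}
We prove that a morphism between the degree two variations of Hodge structure of two smooth projective families is absolute Hodge, and even motivated, on every simple factor with infinite local monodromy. Nothing is assumed about the Hodge numbers or the global monodromy group. We also prove the semisimplicity and isogeny theorems for the associated Galois representations, and a version of these results in every degree. As an application, we answer Mazur's question on phantom abelian varieties for threefolds of geometric genus zero in families where every simple factor of the intermediate Jacobian degenerates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statements of main results}
Deligne conjectured that every Hodge class on a smooth projective complex variety is absolute Hodge. Andr\'e's refinement predicts that every such class is motivated. Both statements are known for abelian varieties \cite{Del82,And96a} and for tensors on the second cohomology of K3 surfaces and of hyperk\"ahler varieties with $b_2>3$ \cite{And96b}. Our purpose is to prove them for correspondences which move in a degenerating family.

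Two methods are in common use. The first is Deligne's Principle B, which transports the conclusion from a fiber where the class is already known to be absolute Hodge. The second characterizes the class by its invariance under monodromy. It goes back to \cite{Del72a} and has been developed in \cite{And96b,Moo17,Urb22}; for related results on Hodge loci, see \cite{Voi07,KOU23}. This method needs information on the monodromy group, and in general it determines a motive only up to a constant factor. For an arbitrary family of surfaces with $p_g>1$, neither a good fiber nor the monodromy group is available.

By a \emph{family} we mean a smooth projective morphism with connected fibers onto a smooth connected quasi-projective complex variety $S$. A variation of Hodge structure (VHS) on $S$ is \emph{simple} if it is nonzero and has no proper nonzero rational sub-VHS. Its local system may be reducible. We say that it \emph{degenerates} if its pullback to some smooth curve has local monodromy of infinite order at a puncture.

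\begin{theorem}\label{thm:surfaces}
Let $f:X\to S$ and $g:Y\to S$ be families, and let $\V\subseteq R^2f_*\Q$ be a simple sub-VHS which degenerates.
\begin{enumerate}[label=\upshape(\alph*)]
\item For every $s\in S$, the subspace $\V_s\subseteq H^2(X_s)$ is a submotive. For every morphism of VHS $\varphi:\V\to R^2g_*\Q$, the map $\varphi_s$ is motivated, and hence absolute Hodge.
\item Suppose that $S,f,g$ are defined over a finitely generated field $k\subset\C$. After a finite extension of $k$, the following holds for every prime $\ell$. The local system $\V\otimes\Q_\ell$ descends to a semisimple lisse subsheaf $\V_\ell\subseteq R^2f_*\Q_\ell$ on $S_k$, and
\[
\Hom_{\mathrm{VHS}}(\V,R^2g_*\Q)\otimes\Q_\ell=\Hom_{S_k}(\V_\ell,R^2g_*\Q_\ell).
\]
\end{enumerate}
\end{theorem}

For example, real or complex multiplication on such a $\V$ is always absolute Hodge. Part (b) extends Faltings' semisimplicity and isogeny theorems to these variations of weight two.

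Our second result concerns a question of Mazur \cite{Maz14}. If an odd cohomology group of a variety over $k$ has Hodge level one, is it, as a Galois representation, a twist of $H^1$ of an abelian variety over $k$? Deligne had treated complete intersections \cite{Del72b}. Achter, Casalaina-Martin and Vial treated the part of $H^3$ of geometric coniveau one, and so all uniruled threefolds \cite{ACV17}. The following theorem requires no algebraic cycles and puts no restriction on the Kodaira dimension.

\begin{theorem}\label{thm:threefolds}
Let $f:X\to S$ be a family whose fibers have $h^{3,0}=0$. Assume that every simple sub-VHS of $R^3f_*\Q$ degenerates. Then for every $s\in S$ the motive $H^3(X_s)(1)$ is isomorphic to $H^1$ of an abelian variety. If $X_s$ has a model $X_0$ over a finitely generated field $k\subset\C$, there is an abelian variety $A_0$ over $k$ such that
\[
H^3(X_{0,\bar k},\Q_\ell(1))\simeq H^1(A_{0,\bar k},\Q_\ell)
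\]
as representations of $\Gal_k$, for every $\ell$.
\end{theorem}

We deduce both results from a statement valid in every degree. Here is a simplified form; see Theorems~\ref{thm:general} and~\ref{thm:galois} for the full one.

\begin{theorem}\label{thm:rough}
Let $f,g$ be families over $S$, let $i\ge2$, and let $\V\subseteq R^if_*\Q$ be a simple sub-VHS. Assume that, at a puncture of some curve mapping to $S$, the logarithm $N$ of the unipotent part of the monodromy satisfies $N^{i-1}\neq0$ on $\V$. Then Theorem~\ref{thm:surfaces} holds with $R^i$ in place of $R^2$.
\end{theorem}

When the whole degenerate fiber is understood, one can also treat Hodge tensors of higher order.

\begin{theorem}\label{thm:tensors}
Let $f:X\to S$ be a family. Assume that its pullback to some smooth curve extends over a puncture to a projective semistable model, with special fiber a reduced simple normal crossing divisor $D=\bigcup D_a$. For nonempty $I$, put $D_I=\bigcap_{a\in I}D_a$. Let $s\in S$ be very general.
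\begin{enumerate}[label=\upshape(\alph*)]
\item If every $D_I$ has abelian motive, then every Hodge class on every power of $X_s$ is motivated.
\item If the cohomology of every $D_I$ is spanned by algebraic classes, then $H^*(X_s)$ satisfies the motivic Mumford--Tate conjecture.
\end{enumerate}
\end{theorem}

For surfaces, the hypothesis of (a) holds as soon as each component $D_a$ has $p_g=0$.

\begin{remark}[What remains open]
We do not prove Deligne's conjecture in full, even for correspondences of degree two. In that degree, Theorem~\ref{thm:general} misses exactly the simple variations which do not degenerate and have no nonzero Hodge class in any fiber or limit. These include the constant transcendental ones, so Hodge classes which do not deform are out of reach. On the other hand, the theorem covers every non-constant simple factor in a pencil of surfaces with semistable fibers or rational double points (Example~\ref{ex:pencils}).
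\end{remark}

\subsection{Ideas of proof}
The flat homomorphisms from $R^if_*\Q$ to $R^ig_*\Q$ form a motive $M$, and the morphisms of VHS are its Hodge classes. The problem is to show that the motivic Galois group fixes them. We embed the relevant part of $M$ into a motive where this can be checked.

\textbf{Boundary motives.}
For an affine curve $C\to S$, the group $H^1_c(C,R^if_*\Q)$ is a mixed motive on which $M$ acts. A Jordan block of size $r+1$ at a puncture contributes a graded piece of weight $i-r$. Pieces of weight at most one come from $H^0$ and $H^1$ of the boundary strata of a compactification, so they are abelian. Hodge classes in weight two come from divisors on these strata.

\textbf{One piece is enough.}
Principle B needs to know a class on an entire fiber. We show that a morphism out of a simple VHS can be tested on any nonzero submotive $P$ of its boundary motive. Indeed, the flat homomorphisms which kill $P$ form a Hodge substructure of $M$. Their common kernel is therefore a sub-VHS, which must contain the simple one. This step replaces the computation of a monodromy group.

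Testing a flat morphism on a few algebraic classes has precedents for $h^{2,0}=1$. Moonen \cite{Moo17} uses fibers where the Picard number jumps, and Guo and Yang \cite[\S3.3]{GY25} use such fibers to compare two flat isomorphisms. The motivic nature of the Leray spectral sequence is due to Arapura \cite{Ara05}. The proof of Theorem~\ref{thm:tensors} is Andr\'e's proof of Principle B \cite{And96a}, carried out at a singular fiber.

\subsection{Notations and conventions}
Varieties are over $\C$ and cohomology has rational coefficients unless stated otherwise. Every VHS is polarizable and admits an integral structure; such VHS of a given weight form a semisimple category. We use freely Deligne's theorem of the fixed part, the global invariant cycle theorem and the semisimplicity of monodromy \cite[\S4]{Del71}. A property holds at a \emph{very general} point if it holds outside a countable union of proper closed subvarieties.

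\section{Motivic preparations}

\subsection{The motives of Nori and Andr\'e}
Let $G$ be the Tannaka group of Nori's category of mixed motives over $\C$ with rational coefficients. By a \emph{motive} we mean a finite dimensional representation of $G$. Its \emph{constituents} are its simple subquotients. A pure motive is \emph{abelian} if it lies in the Tannakian category generated by the cohomology of abelian varieties. We use the following results.

\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The spaces $\Q(1)$, $H^n(U)$ and $H^n_c(U)$ are motives, for every variety $U$. Pullbacks (proper ones for $H_c$), the long exact sequence of an open subset and its complement, cup products, K\"unneth isomorphisms, and Poincar\'e duality on smooth varieties are $G$-equivariant. The usual mixed Hodge structures extend to an exact tensor functor on motives. See \cite[\S\S9.3, 10.1]{HMS17}, and \cite{CG17} for the monoidal realization of Voevodsky's motives.

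\item\label{M2} The weight filtration of a motive consists of submotives. Direct sums of pure motives form a semisimple category, equivalent to Andr\'e's. In particular, for $T$ smooth projective, the $G$-invariants in $H^{2p}(T)(p)$ are exactly the motivated classes. See \cite[\S6]{Ara13} and \cite[\S10.2]{HMS17}.

\item\label{M3} Motivated classes are absolute Hodge. They are unchanged by extension of algebraically closed base fields. Each is defined over a finite extension of a field of definition of the variety, and its $\ell$-adic realizations are Galois invariant over that extension \cite[\S2.5]{And96a}.

\item\label{M4} In a family, a global flat class which is motivated on one fiber is motivated on every fiber \cite[Thm.~0.5]{And96a}.

\item\label{M5} Hodge classes on abelian varieties are motivated \cite[Thm.~0.6.2]{And96a}. Hence Hodge substructures of abelian motives are submotives, and Hodge morphisms between abelian motives are equivariant.
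\end{enumerate}

\subsection{Motives of low weight}

\begin{lemma}\label{lem:strata}
If a variety $U$ has a finite stratification by locally closed subvarieties $U_a$, then every constituent of $H^*_c(U)$ is a constituent of some $H^*_c(U_a)$. If $U$ is the complement of a simple normal crossing divisor $\bigcup D_a$ in a smooth projective variety $\overline U$, then every constituent of $H^*_c(U)$ is a constituent of $H^*(\overline U)$ or of some $H^*(D_I)$.
\end{lemma}

\begin{proof}
The first assertion follows from the long exact sequences in \ref{M1}. For the second, compare $U$ with $\overline U$ and the divisor. Each open stratum of the divisor is the complement of a simple normal crossing divisor in some $D_I$, so we conclude by induction on the dimension.
\end{proof}

\begin{definition}
A pure Hodge structure is \textbf{elementary} if it has weight $0$ or $1$, or is of type $(1,1)$.
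\end{definition}

\begin{lemma}\label{lem:elementary}
Let $U$ be smooth and quasi-projective, and let $B$ be a subquotient of $H^n_c(U)$ which is pure of weight $w$. Then $B$ is a direct summand of $H^w(T)$ for some smooth projective $T$, not necessarily connected. Every elementary Hodge substructure of $B$ is an abelian submotive.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:strata} and weights, each constituent of $B$ occurs in $H^w$ of a smooth projective variety. The first assertion follows from \ref{M2}. If $w\le1$, then $H^w(T)$ is abelian and \ref{M5} applies. If $w=2$, a substructure of type $(1,1)$ is spanned by divisor classes, by the Lefschetz theorem. It is therefore a submotive isomorphic to a sum of copies of $\Q(-1)$.
\end{proof}

\subsection{The motive of flat homomorphisms}

\begin{setup}\label{setup}
Let $f:X\to S$ and $g:Y\to S$ be families, and let $d$ be the relative dimension of $f$. Fix integers $i$ and $c$, and set
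\[
j=i+2c,\qquad \HH=R^if_*\Q,\qquad \K=R^jg_*\Q(c).
\]
Both $\HH$ and $\K$ have weight $i$. Polarize them by means of relatively ample classes and the Lefschetz decomposition. By \ref{M1}, these polarizations are $G$-equivariant on each fiber. Fix $o\in S$ and put
\[
M=\Hom_{\pi_1(S,o)}(\HH_o,\K_o).
\]
For a sub-VHS $\V\subseteq\HH$, let $M_\V\subseteq M$ be the subspace of maps vanishing on $\V^\perp$. We identify it with $\Hom_{\pi_1(S,o)}(\V_o,\K_o)$.
\end{setup}

Let $Z=X\times_SY$. A class $\gamma\in H^{2d+2c}(Z)(d+c)$ restricts to a correspondence on $X_o\times Y_o$. Taking its action in degree $i$ defines an equivariant map
\begin{equation}\label{eq:r}
r:H^{2d+2c}(Z)(d+c)\longrightarrow\Hom(\HH_o,\K_o).
\end{equation}
Its image is $M$, by the global invariant cycle theorem and the K\"unneth formula. Thus $M$ is a pure motive of weight zero. By the theorem of the fixed part, evaluation $M\otimes\HH\to\K$ is a morphism of VHS, where $M$ is regarded as constant. The Hodge classes in $M_\V$ are the morphisms of VHS $\V\to\K$.

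\section{Boundary motives}

Let $C$ be a smooth connected affine curve with a morphism $C\to S$, possibly constant, whose image contains $o$. We omit pullbacks to $C$ from the notation for local systems.

For every VHS $\V$ on $S$, the group $H^1_c(C,\V)$ carries a mixed Hodge structure. It is functorial in $\V$ and compatible with tensoring by constant Hodge structures. For $\V=\HH$ it agrees with the one induced by the Leray spectral sequence; see \cite{Zuc79}, \cite{Sai90} and \cite[Ch.~14]{PS08}. For an integer $w$, set
\[
B_w(\V)=\Gr^W_wH^1_c(C,\V).
\]
This functor is additive. It is therefore exact on the semisimple category of VHS of weight $i$ on $S$.

\subsection{The action of flat homomorphisms}

\begin{proposition}\label{prop:action}
The groups $H^1_c(C,\HH)$ and $H^1_c(C,\K)$ are quotient motives of $H^{i+1}_c(X_C)$ and $H^{j+1}_c(Y_C)(c)$. The map
\[
M\otimes H^1_c(C,\HH)\longrightarrow H^1_c(C,\K),\qquad \psi\otimes u\longmapsto\psi_*u,
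\]
is equivariant. Hence it induces an equivariant map $M\otimes B_w(\HH)\to B_w(\K)$ for every $w$.
\end{proposition}

\begin{proof}
The motive $M$ is a submotive of the analogous motive for the families over $C$. So we may assume that $S=C$.

A local system on $C$ has compactly supported cohomology only in degrees $1$ and $2$. The Leray spectral sequence therefore gives an exact sequence
\[
0\to H^2_c(C,R^{i-1}f_*\Q)\to H^{i+1}_c(X)\to H^1_c(C,\HH)\to0.
\]
For any local system $\mathbb L$, the map $H^2_{\{o\}}(C,\mathbb L)\to H^2_c(C,\mathbb L)$ is the surjection of $\mathbb L_o(-1)$ onto its coinvariants. So the first term of the sequence is the image of the Gysin map $H^{i-1}(X_o)(-1)\to H^{i+1}_c(X)$. This map is the transpose of a restriction map, and is thus equivariant. This proves the first assertion for $\HH$, and the same argument applies to $\K$.

Let $a:Z\to X$ and $b:Z\to Y$ be the projections, which are smooth and proper. Consider
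\begin{equation}\label{eq:corr}
H^{2d+2c}(Z)(d+c)\otimes H^{i+1}_c(X)\longrightarrow H^{j+1}_c(Y)(c),\qquad
\gamma\otimes u\longmapsto b_*(\gamma\cup a^*u).
\end{equation}
This is equivariant by \ref{M1}, since $b_*$ is the transpose of $b^*$ under Poincar\'e duality.

For fixed $\gamma$, the map \eqref{eq:corr} is obtained by taking compactly supported hypercohomology of the composite
\[
Rf_*\Q\xrightarrow{a^*}R(fa)_*\Q\xrightarrow{\gamma}R(gb)_*\Q(d+c)[2d+2c]\xrightarrow{b_*}Rg_*\Q(c)[2c]
\]
in the derived category of $C$. On the $i$th cohomology sheaves this composite is $r(\gamma)$. By functoriality of the Leray spectral sequence, \eqref{eq:corr} induces $\gamma\otimes u\mapsto r(\gamma)_*u$ on the quotients $H^1_c$. Since $r$ is an equivariant surjection onto $M$, the action of $M$ is equivariant. The last assertion follows because $M$ is pure of weight zero.
\end{proof}

\subsection{Limits of Hodge structures}
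Let $x$ be a puncture of $C$ at which $\V\subseteq\HH$ has unipotent monodromy, with logarithm $N$. Let $\V_x$ be the limit mixed Hodge structure \cite{Sch73}. Its weight filtration is the monodromy filtration centered at $i$. So a Jordan block of size $r+1$ contributes to $\ker N\subseteq\V_x$ in weight $i-r$.

\begin{definition}\label{def:anchored}
A sub-VHS $\V\subseteq\HH$ is \textbf{anchored in weight $w$} if, for some such $C\to S$ and $x$, the Hodge structure $\Gr^W_w(\ker N)$ has a nonzero elementary substructure. It is \textbf{anchored} if this holds for some $w$.
\end{definition}

We allow $N=0$. In particular, every fiber of $\V$ occurs as a limit.

\begin{lemma}\label{lem:limit}
If $\V$ is anchored in weight $w$, then for a suitable $C\to S$ the Hodge structure $B_w(\V)$ has a nonzero elementary substructure.
\end{lemma}

\begin{proof}
Take $C$ and $x$ as in the definition, and delete one more point $x'$ from $C$. Let $\jmath:C\to\overline C$ be the smooth compactification. The inclusion $\jmath_!\V\subseteq\jmath_*\V$ gives an exact sequence of mixed Hodge structures \cite{Zuc79,Sai90}
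\[
H^0(C,\V)\longrightarrow\bigoplus_{y\in\overline C\smallsetminus C}(\jmath_*\V)_y\longrightarrow H^1_c(C,\V),
\]
in which $(\jmath_*\V)_x=\ker N$. A flat section which vanishes near $x'$ is zero. So $\ker N\to H^1_c(C,\V)$ is injective, and it remains injective on weight graded pieces.
\end{proof}

\begin{lemma}\label{lem:criteria}
Let $\V\subseteq R^if_*\Q$ be a sub-VHS.
\begin{enumerate}[label=\upshape(\alph*)]
\item If $i\ge2$ and $N^{i-1}\ne0$ at some puncture, then $\V$ is anchored in weight at most $1$.
\item If $i=2$ and some fiber of $\V$ contains a nonzero Hodge class, then $\V$ is anchored.
\item If $i=3$, $\V^{3,0}=0$ and $\V$ degenerates, then $\V$ is anchored.
\end{enumerate}
\end{lemma}

\begin{proof}
Local monodromy is quasi-unipotent, so we may make it unipotent by passing to a finite cover of the curve. In (a) there is a Jordan block of size at least $i$, and by the monodromy theorem its size is at most $i+1$. It contributes to $\ker N$ in weight $1$ or $0$. Part (b) is the case $N=0$.

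In (c) we have $N\neq0$, and the limit Hodge filtration satisfies $F^1=\V_x$ and $F^3=0$. By Hodge symmetry, every type $(p,q)$ occurring in $\Gr^W\V_x$ has $p,q\in\{1,2\}$. So the weights lie between $2$ and $4$, and $N^2=0$. It follows that $W_2=\operatorname{im}N$ is a nonzero substructure of $\ker N$ of type $(1,1)$.
\end{proof}

\begin{example}\label{ex:pencils}
Suppose that $S$ is open in $\mathbb P^1$ and that $f$ extends to a flat projective family of surfaces over $\mathbb P^1$. Assume that each singular fiber is either semistable or has only rational double points. Then every simple $\V\subseteq R^2f_*\Q$ with nontrivial monodromy is anchored.

Indeed, $\pi_1(S)$ is generated by loops around the punctures, so some local monodromy $T$ acts nontrivially on $\V$. At a semistable fiber $T$ is unipotent, and Lemma~\ref{lem:criteria}(a) applies. At a fiber with rational double points, $T$ has finite order and $(T-1)\V$ lies in the span of the vanishing cycles. In Brieskorn's simultaneous resolution these become classes of exceptional curves, so they have type $(1,1)$ in the limit.
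\end{example}

\section{Proofs of theorems}

\subsection{A general statement}
We keep Set-up~\ref{setup} and the curve $C$. The key step is the following.

\begin{proposition}\label{prop:key}
Let $\V\subseteq\HH$ be a simple sub-VHS. Let $P\subseteq B_w(\V)$ be a nonzero subspace which is a submotive of $B_w(\HH)$. Then there is a submotive $M_1\subseteq M$ containing $M_\V$ on which the equivariant map
\[
\mathrm{ev}:M\longrightarrow\Hom(P,B_w(\K)),\qquad\psi\longmapsto\psi_*|_P,
\]
is injective.
\end{proposition}

\begin{proof}
The map $\mathrm{ev}$ is equivariant by Proposition~\ref{prop:action}. Its kernel $M_0$ is thus a submotive of $M$, and in particular a Hodge substructure. Evaluation defines a morphism of VHS
\[
\HH\longrightarrow M_0^\vee\otimes\K.
\]
Its kernel $\HH'$ is the sub-VHS on which all elements of $M_0$ vanish. The functor $B_w$ is exact, and $B_w(M_0^\vee\otimes\K)=M_0^\vee\otimes B_w(\K)$ because $M_0$ is constant of weight zero. Therefore
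\[
B_w(\HH')=\{u\in B_w(\HH)\mid\psi_*u=0\text{ for all }\psi\in M_0\}\supseteq P.
\]
By exactness again,
\[
B_w(\V\cap\HH')=B_w(\V)\cap B_w(\HH')\supseteq P\neq0.
\]
As $\V$ is simple, we get $\V\subseteq\HH'$. In other words, every element of $M_0$ vanishes on $\V$.

The polarizations of $\HH_o$ and $\K_o$ induce a $G$-invariant polarization of $\Hom(\HH_o,\K_o)$. Let $M_1$ be the orthogonal complement of $M_0$ in $M$. It is a submotive. A polarization is nondegenerate on every Hodge substructure, so $M_1\cap M_0=0$ and $\mathrm{ev}$ is injective on $M_1$. Finally, the decomposition
\[
\Hom(\HH_o,\K_o)=\Hom(\V_o,\K_o)\oplus\Hom(\V_o^\perp,\K_o)
\]
is orthogonal. The first summand contains $M_\V$, and we have just seen that the second contains $M_0$. Hence $M_\V\subseteq M_1$.
\end{proof}

Note that the proof does not assume that $\V_o$ is a submotive of $\HH_o$.

\begin{theorem}\label{thm:general}
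In Set-up~\ref{setup}, assume that $c\le0$. Let $\V\subseteq R^if_*\Q$ be a simple anchored sub-VHS, and let $\varphi:\V\to R^{i+2c}g_*\Q(c)$ be a morphism of VHS, extended by zero on $\V^\perp$. Then $\varphi_s$ is motivated for every $s\in S$. In particular, the orthogonal projector onto $\V_s$ is motivated.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:limit}, choose $C\to S$ and a nonzero elementary Hodge substructure $P\subseteq B_w(\V)$. Take $o$ in the image of $C$. By Proposition~\ref{prop:action} and Lemma~\ref{lem:elementary}, $P$ is an abelian submotive of $B_w(\HH)$.

Let $P'=\varphi_*P\subseteq B_w(\K)$. Then $P'(-c)$ is a Hodge substructure of $\Gr^W_{w+2c}H^1_c(C,R^jg_*\Q)$. If $c=0$, it is a quotient of $P$, and hence elementary. If $c<0$, then $w+2c\le0$, so it is either zero or of weight zero. In every case Lemma~\ref{lem:elementary} shows that $P'$ is an abelian submotive of $B_w(\K)$.

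By \ref{M5}, the Hodge morphism $\varphi_*:P\to P'$ is equivariant. This says that $G$ fixes $\mathrm{ev}(\varphi)$. By Proposition~\ref{prop:key}, $\varphi$ lies in a submotive on which $\mathrm{ev}$ is injective. So $G$ fixes $\varphi_o$, which is therefore motivated by \ref{M2}. By \ref{M4}, so is every $\varphi_s$.

For the last assertion, take $g=f$, $c=0$, and let $\varphi$ be the inclusion.
\end{proof}

\subsection{Galois representations}

\begin{theorem}\label{thm:galois}
In Set-up~\ref{setup}, assume that $c=0$ and that $S,f,g$ are defined over a finitely generated field $k\subset\C$. Let $\V\subseteq R^if_*\Q$ be simple and anchored in weight $w\le1$. After a finite extension of $k$, the following holds for every $\ell$.
\begin{enumerate}[label=\upshape(\alph*)]
\item The local system $\V\otimes\Q_\ell$ descends to a lisse subsheaf $\V_\ell\subseteq R^if_*\Q_\ell$ on $S_k$.
\item We have $\Hom_{\mathrm{VHS}}(\V,R^ig_*\Q)\otimes\Q_\ell=\Hom_{S_k}(\V_\ell,R^ig_*\Q_\ell)$.
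\item The sheaf $\V_\ell$ is semisimple.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $k''/k$ be a finitely generated extension, and let $k'$ be the algebraic closure of $k$ in $k''$. Then $k'/k$ is finite and $\pi_1^{\text{\'et}}(S_{k''})\to\pi_1^{\text{\'et}}(S_{k'})$ is surjective. So it suffices to prove the theorem after a finitely generated extension of $k$. Choose $C$, $P$ and $o$ as in the previous proof, and assume that $o\in S(k)$. Then $\pi_1^{\text{\'et}}(S_k)$ is the semidirect product of the geometric fundamental group with $\Gal_k$.

(a) By Theorem~\ref{thm:general} and \ref{M3}, we may assume that the projector onto $\V_o$ is defined over $k$. It commutes with both factors of the semidirect product.

(b) Since this projector is motivated, $M_\V$ is a submotive of $M$. By Proposition~\ref{prop:key} it embeds into $\Hom(P,B_w(\K))$. By Lemma~\ref{lem:elementary}, it is therefore a direct summand of $\Hom(H^w(T),H^w(T'))$ for some smooth projective $T$ and $T'$. If $w=0$, this motive is trivial. If $w=1$, it equals $\Hom(H^1(A),H^1(A'))$ for two abelian varieties $A$ and $A'$.

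Enlarge $k$ so that these varieties, the motivated maps involved, and all homomorphisms $A'\to A$ are defined over $k$. By Faltings' theorems over finitely generated fields \cite{Fal84}, the representation $\Hom(H^1(A),H^1(A'))\otimes\Q_\ell$ of $\Gal_k$ is semisimple, and its invariants are spanned by the Hodge classes. Both properties pass to the summand $M_\V\otimes\Q_\ell$, and both are clear if $w=0$. Now (b) follows, because its right hand side is $(M_\V\otimes\Q_\ell)^{\Gal_k}$.

(c) Let $\Gamma$ and $\Gamma_{\mathrm{geo}}$ be the Zariski closures of the arithmetic and geometric monodromy groups in $\GL(\V_{\ell,o})$. Let $R$ be the unipotent radical of $\Gamma$. The normal subgroup $\Gamma_{\mathrm{geo}}$ is reductive, so $R\cap\Gamma_{\mathrm{geo}}=1$ and these two normal subgroups commute. Thus $R$ lies in the unit group of the semisimple algebra
\[
\mathcal E=\End_{\Gamma_{\mathrm{geo}}}(\V_{\ell,o}).
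\]
Apply the proof of (b) with $g=f$. Since $\mathcal E\subseteq M_\V\otimes\Q_\ell$, the conjugation action of $\Gamma$ on $\mathcal E$ is semisimple. So $R$ acts trivially, which means that it lies in the center of $\mathcal E$. This center is an \'etale algebra, whose unit group is a torus. Hence $R=1$ and $\V_\ell$ is semisimple.
\end{proof}

\subsection{Specializations to Theorems~\ref{thm:surfaces}, \ref{thm:threefolds} and~\ref{thm:rough}}
Theorem~\ref{thm:rough} follows from Lemma~\ref{lem:criteria}(a) and Theorems~\ref{thm:general} and~\ref{thm:galois}. A quasi-unipotent operator of infinite order has $N\neq0$, so Theorem~\ref{thm:surfaces} is its case $i=2$.

\begin{proof}[Proof of Theorem~\ref{thm:threefolds}]
The VHS $R^3f_*\Q(1)$ has types $(1,0)$ and $(0,1)$. By \cite[4.4.3]{Del71}, there are an abelian scheme $g:Y\to S$ and an isomorphism of VHS
\[
\varphi:R^3f_*\Q\xrightarrow{\ \sim\ }R^1g_*\Q(-1).
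\]
Write the source as an orthogonal sum of simple sub-VHS. Each of them is anchored, by Lemma~\ref{lem:criteria}(c). By Theorem~\ref{thm:general} with $i=3$ and $c=-1$, the map $\varphi_s$ is a sum of motivated maps. So $H^3(X_s)(1)\simeq H^1(A)$ as motives, where $A=Y_s$.

Now let $X_0$ be a model of $X_s$ over $k$. Conjugating this isomorphism by $\sigma\in\Aut(\C/\bar k)$ gives $H^1(\sigma A)\simeq H^1(A)$ as motives, so $\sigma A$ is isogenous to $A$. Fix a polarization of $A$. Up to isomorphism, only countably many polarized abelian varieties are isogenous to $A$. Hence the moduli point of $A$ has a countable orbit under $\Aut(\C/\bar k)$. As $\bar k$ is countable, this point is defined over $\bar k$.

By \ref{M3}, both $A$ and the isomorphism of motives descend to a finite Galois extension $k'$ of $k$. Let $A'$ be the Weil restriction to $k$ of this model of $A$. The conjugates of the isomorphism under $\Gal(k'/k)$ together give an injective motivated map
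\[
H^3(X_0)(1)\longrightarrow H^1(A')
\]
defined over $k$. Its image is a Hodge substructure, so it equals $H^1(A'_{\bar k}/A'')$ for a unique abelian subvariety $A''\subseteq A'_{\bar k}$. The $\ell$-adic realization of the image is Galois stable, so $A''$ is defined over $k$. We take $A_0=A'/A''$.
\end{proof}

\subsection{Tensors of higher order}

\begin{lemma}\label{lem:invariants}
In the setting of Theorem~\ref{thm:tensors}(a), let $S'\to S$ be a connected finite \'etale cover. There is a point $t\in S'$ such that the motive $H^m(X_t^n)^{\pi_1(S',t)}$ is abelian for all $m$ and $n$. In the setting of (b), it is a sum of Tate motives.
\end{lemma}

\begin{proof}
Let $C\to S$ be the given curve and $x$ the given puncture. Let $C'$ be a component of $C\times_SS'$, let $x'$ be a puncture above $x$, and let $t$ be the image of a point of $C'$. The invariants of $\pi_1(S')$ form a submotive of the invariants of $\pi_1(C')$, so it suffices to treat the latter.

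Take the $n$-fold fiber power of the semistable model and pull it back to $C'\cup\{x'\}$. Along its special fiber $D^n$, it is given locally analytically by equations
\[
z_{1,1}\cdots z_{1,r_1}=\dots=z_{n,1}\cdots z_{n,r_n}=u^e,
\]
where $u$ is a parameter at $x'$ and $e$ is the ramification index. This is a toroidal embedding without self-intersection. Its boundary strata are the products of $n$ open strata of $D$. By \cite[Ch.~II, \S2]{KKMS73}, a subdivision of its cone complex gives a projective resolution $W$, which is an isomorphism over $C'$. Each stratum of the special fiber $W_{x'}$ is a torsor under a split torus over one of these products.

Such a torsor is a tower of complements of zero sections in line bundles. So the constituents of its compactly supported cohomology are Tate twists of those of its base. By Lemma~\ref{lem:strata} and the K\"unneth formula, every constituent of $H^*(W_{x'})$ is a Tate twist of a constituent of some $H^*(D_{I_1})\otimes\dots\otimes H^*(D_{I_n})$. These are abelian in case (a) and Tate in case (b).

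Complete $W$ to a smooth projective variety $\overline W$ over $\overline{C'}$. The equivariant restriction map
\[
H^m(\overline W)\longrightarrow H^m(X_t^n)^{\pi_1(C')}
\]
is surjective, by the global invariant cycle theorem. A class which vanishes on $W_{x'}$ vanishes on a neighborhood of it, hence on the nearby fibers, and hence on $X_t^n$. So the target is a subquotient of $H^m(W_{x'})$. Being pure, it is the direct sum of its constituents.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensors}]
For very general $s$, the connected algebraic monodromy group $\Mon^\circ$ is contained in the Mumford--Tate group $\mathrm{MT}$ of $H^*(X_s)\oplus\Q(1)$ \cite[Prop.~7.5]{Del72a}.

(a) By this inclusion, a Hodge class on $X_s^n$ extends to a flat section over some connected finite \'etale cover $S'$ of $S$. By the theorem of the fixed part, its value at the point $t$ of Lemma~\ref{lem:invariants} is a Hodge class. This value lies in an abelian motive, so it is motivated by \ref{M5}. We conclude by \ref{M4}.

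(b) Choose a finitely generated field of definition $k$ of $f$. As $s$ is very general, we may assume that it lies over the generic point of $S_k$. Let $G_{\mathrm{mot}}$ be the image of $G$ in $\GL(H^*(X_s))\times\GL(\Q(1))$. Let $G_\ell^\circ$ be the identity component of the Zariski closure of the image of $\Gal_{k(S)}$ in the $\ell$-adic realization. The assertion to be proved is that
\[
\mathrm{MT}=G_{\mathrm{mot}}\qquad\text{and}\qquad G_\ell^\circ=G_{\mathrm{mot}}\otimes\Q_\ell.
\]

Let $\Gamma$ be the connected reductive group generated by $\Mon^\circ$ and the weight cocharacter. Then $\Gamma\subseteq\mathrm{MT}\subseteq G_{\mathrm{mot}}$. By the K\"unneth formula and Poincar\'e duality, every tensor space of $H^*(X_s)\oplus\Q(1)$ is a sum of motives $H^m(X_s^n)(p)$. The $\Gamma$-invariants in such a summand vanish unless $m=2p$. In that case they are the classes fixed by a subgroup of finite index of $\pi_1(S)$. These classes are all motivated, by Lemma~\ref{lem:invariants} and \ref{M4}. A reductive group is the pointwise stabilizer of its invariant tensors \cite[Prop.~3.1]{Del82}. Hence $G_{\mathrm{mot}}\subseteq\Gamma$, and the three groups are equal.

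By \ref{M3}, we have $G_\ell^\circ\subseteq\Gamma\otimes\Q_\ell$. The group $G_\ell^\circ$ contains $\Mon^\circ\otimes\Q_\ell$, which has codimension one in $\Gamma\otimes\Q_\ell$ and acts trivially on $\Q_\ell(1)$. The cyclotomic character of $k(S)$ has infinite order, so $G_\ell^\circ$ acts nontrivially on $\Q_\ell(1)$. Therefore $G_\ell^\circ=\Gamma\otimes\Q_\ell$.
\end{proof}

\end{document}
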